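\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ga}{G_{\mathrm a}}
\newcommand{\Gm}{G_{\mathrm m}}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\Pen}{\mathcal P}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ol}{\overline}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}

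\title[Algebraic matroids and the Zariski topology]{Algebraic matroids determine fields, and the Zariski topology determines varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a field extension of transcendence degree at least three is determined, up to perfect closure, by its algebraic matroid. This was known in transcendence degree at least five, by work of Evans--Hrushovski and Gismatullin. More generally, we find all algebraic representations of this matroid. In positive characteristic each of them comes from a field embedding, and any finite part of the field structure is already forced by a finite submatroid.

We use this to prove that every homeomorphism between normal projective varieties of dimension at least three, over arbitrary fields, comes from an isomorphism of their perfections. This extends the reconstruction theorem of Koll\'ar, Lieblich, Olsson and Sawin to positive characteristic, including finite fields, and to all threefolds in characteristic zero. In both theorems the bound three is optimal.

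The proof uses the Group Configuration Theorem for one-dimensional groups only. The link with topology is a test that detects whether a divisor has a single branch along a subvariety of codimension two.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A field extension $K\subset L$ carries a matroid with ground set $L$, in which the rank of a set is its transcendence degree over $K$. The linear counterpart of this matroid is a projective space. By the fundamental theorem of projective geometry, a projective space of rank at least three remembers its field of scalars. In this paper we prove the corresponding theorem for algebraic dependence, with the same bound on the rank. We then use it to reconstruct varieties from their underlying topological spaces.

We always assume that $K$ is algebraically closed in $L$, which does not affect the matroid. Let $F\subset\Omega$ be algebraically closed fields. A \emph{representation} of a subset $T\subseteq L$ is a function $\phi\colon T\to\Omega$ such that
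\[
\trdeg_F\phi(S)=\trdeg_K S\qquad\text{for all finite }S\subseteq T.
\]
Two representations $\phi,\phi'$ are \emph{equivalent} if $\phi(x)$ and $\phi'(x)$ are interalgebraic over $F$ for every $x$. In characteristic zero there are representations of the form
\begin{equation}\label{eq:diff}
x\longmapsto\sum_i\sigma(\partial x/\partial x_i)\,\xi_i,
\end{equation}
where $(x_i)$ is a transcendence basis of $L$ over $K$, the map $\sigma\colon L\to F$ is an embedding, and the $\xi_i\in\Omega$ are algebraically independent over $F$. This is Ingleton's linearization \cite{Ing}.

\begin{theorem}\label{thm:rep}
Let $K\subset L$ have transcendence degree at least three.
\begin{enumerate}
\item In characteristic $p>0$, every representation of $L$ is equivalent to a field embedding $L\to\Omega$. The embedding is unique up to an integer power of the Frobenius.
\item In characteristic zero, every representation of $L$ is equivalent to a unique field embedding $L\to\Omega$ or to a representation of the form \eqref{eq:diff}.
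\item In characteristic $p>0$, every finite $S\subset L$ lies in a finite $T\subset L$ with the following property. For each representation $\phi$ of $T$, in any $F\subset\Omega$, there is a ring homomorphism $\FF_p[S]\to\Omega$ which is equivalent to $\phi$ on $S$.
\end{enumerate}
\end{theorem}

The \emph{geometry} of $K\subset L$ is obtained from the matroid by deleting $K$ and identifying interalgebraic elements. We write $L^\perf$ for the perfect closure of a field and $X^\perf$ for the perfection of a scheme. These operations change neither the geometry nor the topological space $|X|$. In characteristic zero both of them, and the Frobenius, are understood to be the identity.

\begin{theorem}\label{thm:ftpg}
Let $K\subset L$ and $K'\subset L'$ have transcendence degree at least three. Every isomorphism between their geometries is induced by a field isomorphism $L^\perf\to L'^\perf$ taking $K^\perf$ onto $K'^\perf$. It is unique up to a power of the Frobenius.
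\end{theorem}

\begin{theorem}\label{thm:top}
Let $X$ and $Y$ be normal projective varieties of dimension at least three over arbitrary fields $k$ and $k'$. Every homeomorphism $|X|\to|Y|$ is induced by an isomorphism of schemes $X^\perf\to Y^\perf$. It is unique up to a power of the Frobenius.
\end{theorem}

For example, $\PP^3_k$ and $\PP^3_{k'}$ are homeomorphic if and only if $k^\perf\simeq k'^\perf$. Neither theorem holds with two in place of three. A geometry of rank two is a single line, so every permutation of its points is an automorphism. The projective planes over $\ol\FF_p$ and $\ol\FF_\ell$ are homeomorphic for all primes $p,\ell$, by a theorem of Wiegand and Krauter \cite{WK}.

\subsection{Reconstructing fields and varieties}
Evans and Hrushovski classified the projective planes in the geometry of an extension of algebraically closed fields \cite{EH91}. They then proved Theorem~\ref{thm:ftpg} for such extensions in transcendence degree at least five \cite{EH95}, leaving degrees three and four open. Gismatullin \cite{Gis} removed the assumption that the fields are algebraically closed, again in degree at least five. Five is the rank of the configuration that describes the affine group acting on a line. The same bound appears in applications such as \cite{Top}. Reconstruction in lower degree is known when the multiplicative group modulo constants is given as well \cite{BT,CaP}.

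Boege and Yashfe \cite{BY} recently found a finite matroid whose representations must involve the affine group and the Frobenius, and they deduced that algebraicity of matroids is undecidable. One obstacle they point out is the difficulty of forcing a prescribed group to appear. Theorem~\ref{thm:rep}(3) shows that a finite matroid can force any prescribed variety over $\ol\FF_p$; see Corollary~\ref{cor:univ}.

Koll\'ar, Lieblich, Olsson and Sawin \cite{KLOS} proved the conclusion of Theorem~\ref{thm:top} in characteristic zero in three cases: dimension at least four, dimension three over finitely generated fields, and dimension at least two over uncountable fields. They left positive characteristic as an open problem. Castle and O'Gorman \cite{CO} treat uncountable algebraically closed fields of any characteristic by model-theoretic methods. Theorem~\ref{thm:top} settles the problem for normal projective varieties of dimension at least three, with no condition on the field. We do not treat surfaces.

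\subsection{Overview of the proof}
We never construct the affine group. The Group Configuration Theorem turns a representation $\phi$ into an additive map $\lambda$ from $L$ to the points of a one-dimensional group $G$, taken modulo constants. Fix a nonzero $t\in L$ and enlarge the constants by $\phi(t)$. Then $x\mapsto\lambda(x)$ and $x\mapsto\lambda(tx)$ describe the same configuration, so they differ by a quasi-automorphism $\alpha_t$ of $G$. To compare $\alpha_s$ and $\alpha_t$ with $\alpha_{s+t}$ and $\alpha_{st}$, one test element independent of $s,t$ is enough. Thus rank three suffices to show that $\alpha$ is a ring homomorphism. If $\alpha$ is defined over $F$ then $\lambda$ is a derivation, and otherwise $\alpha$ yields the embedding. Viewing multiplication as an action on the additive group is the idea behind the Field Configuration Theorem too. The new point is to let the field of constants vary with $t$.

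For Theorem~\ref{thm:top}, the points of the geometry of $k\subset k(X)$ are the pencils of divisors on $X$. We must show that a homeomorphism takes pencils to pencils. A family of divisors which meet each other along an irreducible base locus need not be algebraic. We show that it is algebraic if each member has a single branch along the base locus. In dimension at least three there is a topological certificate for this: every curve in a suitable two-dimensional local ring of the member is cut out by a divisor of $X$. The study of pencils as topological objects, and the use of set-theoretic complete intersections, both come from \cite{KLOS}.

\section{Preliminaries}\label{sec:prelim}

\subsection{One-dimensional groups}\label{sec:groups}
Fix algebraically closed fields $F\subset\Omega$, and let $\acl$ denote algebraic closure over $F$ in $\Omega$. A \emph{closed field} is an algebraically closed field between $F$ and $\Omega$. If closed fields $E_1,E_2$ are independent over $F$, then $E_1\cap E_2=F$, and every element of $\Aut(E_1/F)$ extends to an automorphism of $\Omega$ fixing $E_2$ pointwise.

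By a \emph{group} we mean a connected one-dimensional algebraic group over $F$, written additively. For a group $G$ and a closed field $E$, let $D_E$ be the skew field of fractions of the ring of endomorphisms of $G$ defined over $E$. Put
\[
V_E=G(\Omega)/G(E).
\]
Nonzero endomorphisms act bijectively on $V_E$, so it is a left vector space over $D_E$. For $E\subseteq E'$ we have $D_E\subseteq D_{E'}$, and the quotient map $V_E\to V_{E'}$ is $D_E$-linear. An element $v\in V_F$ has a well-defined closure $\acl(v)$, and $v$ vanishes in $V_E$ exactly when $\acl(v)\subseteq E$.

We use the following facts; see \cite{EH91} and \cite[Sections 2.4 and 3.1]{BY}.
\begin{itemize}
\item If $G\not\simeq\Ga$, then $D_\Omega$ is a finite-dimensional $\QQ$-algebra.
\item If $G=\Ga$, then $D_E=E$ in characteristic zero. In characteristic $p$ it is the skew field of fractions of $E[\tau]$, where $\tau c=c^p\tau$. We then expand its elements as Laurent series $\sum_{i\ge r}c_i\tau^i$ over $E$. If $c_r\neq0$, we call $r$ the \emph{order}.
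\item A \emph{quasi-isomorphism} is a connected one-dimensional subgroup of $G\times G'$ which projects onto both factors. If it is defined over $E$, it induces an additive bijection between the two spaces $V_E$ which preserves algebraic closures over $E$. For $G=G'$, the quasi-isomorphisms over $E$ correspond bijectively to the elements of $D_E^\times$, with the same action on $V_E$.
\end{itemize}
By the last fact, an element of $D_E$ fixed by $\Aut(E/F)$ lies in $D_F$.

\begin{theorem}[Group Configuration Theorem; see {\cite{EH91}}]\label{thm:gc}
Suppose that six elements of $\Omega$ have the same matroid over $F$ as the linear forms
\[
x,\quad y,\quad z,\quad x+y,\quad y+z,\quad x+y+z.
\]
Then there are a group $G$ and independent generics $a,b,c\in G(\Omega)$ such that the six elements are interalgebraic over $F$ with $a$, $b$, $c$, $a+b$, $b+c$, $a+b+c$, respectively.
\end{theorem}

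The theorem is often stated with additional independent parameters. These can be specialized into $F$, since $F$ is algebraically closed. The next lemma is also standard; it is the one-dimensional case of the quasi-isomorphism theorem in \cite[Section 3.2]{BY}.

\begin{lemma}\label{lem:qi}
Let $a,b\in G(\Omega)$ be independent generics over a closed field $E$, and let $a',b'\in G'(\Omega)$. Suppose that $a',b',a'+b'$ are interalgebraic over $E$ with $a,b,a+b$, respectively. Then some quasi-isomorphism over $E$ takes the classes of $a,b$ to those of $a',b'$.
\end{lemma}

\begin{proof}
Let $C_1,C_2,C_3\subset G\times G'$ be the loci over $E$ of $(a,a')$, $(b,b')$ and their sum. These are irreducible curves, and $C_1+C_2\subseteq C_3$ by independence. Thus $C_1+c=C_3$ for all $c\in C_2$, and the stabilizer of $C_1$ contains $C_2-C_2$. Its identity component is therefore one-dimensional, and both $C_1$ and $C_2$ are cosets of it.
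\end{proof}

\begin{lemma}\label{lem:const}
Let $E_1,E_2$ be independent closed fields. Let $v,w\in V_F$ satisfy $v\ne0$ and $\acl(v),\acl(w)\subseteq E_1$. If $w=\beta v$ in $V_{E_2}$ with $\beta\in D_{E_2}$, then $\beta\in D_F$ and $w=\beta v$ in $V_F$.
\end{lemma}

\begin{proof}
Since $v\neq0$ in $V_{E_2}$, the equation determines $\beta$. Every element of $\Aut(E_2/F)$ has an extension fixing $v$ and $w$, so it fixes $\beta$. Hence $\beta\in D_F$. Finally $\acl(w-\beta v)\subseteq E_1\cap E_2=F$.
\end{proof}

\begin{lemma}\label{lem:comm}
Let $G=\Ga$ in characteristic $p$, and let $E_1,E_2$ be independent closed fields. Suppose that $\alpha\in D_{E_1}\setminus D_F$ commutes with $\beta\in D_{E_2}\setminus D_F$. Then $\alpha$ has order zero and its constant coefficient is not in $F$.
\end{lemma}

\begin{proof}
Write $\beta=\sum b_j\tau^j$. Suppose that $\beta$ commutes with a nonzero element $\sum_{i\geq r}c_i\tau^i\in D_{E_1}$ of order $r\ne0$. If the coefficients of $\beta$ preceding $b_j$ lie in $E_1$, comparison of the coefficients of $\tau^{r+j}$ gives
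\[
c_rb_j^{p^r}-c_r^{p^j}b_j\in E_1.
\]
As $r\neq0$, this makes $b_j$ algebraic over $E_1$. By induction all $b_j$ lie in $E_1\cap E_2=F$. Then $\beta$ is fixed by $\Aut(E_2/F)$, contrary to $\beta\notin D_F$. So every nonzero element of $D_{E_1}$ commuting with $\beta$ has order zero.

This applies to $\alpha$. It also applies to $\alpha-\alpha'$, where $\alpha'\ne\alpha$ is a conjugate of $\alpha$ under $\Aut(E_1/F)$, because the automorphism has an extension fixing $\beta$. So $\alpha$ and $\alpha'$ have different constant coefficients.
\end{proof}

\subsection{Varieties and divisors}
A variety is an integral separated scheme of finite type over a field. Its topological space includes the non-closed points. Closed subsets are given the reduced structure. A \emph{geometric component} is an irreducible component of the base change to the algebraic closure. We write $Z(s)$ for the zero set of $s$.

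\begin{lemma}\label{lem:bertini}
Let $X$ be a projective variety over $k$ and $\LL$ a very ample line bundle. Let $W\subseteq X$ be closed and geometrically irreducible, of dimension at least two. Let $x\in W$ be a closed point and $N$ a proper subspace of $\mm_x/\mm_x^2$, where $\mm_x\subset\OO_{X,x}$ is the maximal ideal. For all large $m$ there is $s\in H^0(X,\LL^m)$ which vanishes at $x$, has class outside $N$, and makes $W\cap Z(s)$ geometrically irreducible of dimension $\dim W-1$.
\end{lemma}

\begin{proof}
For large $m$, forms of degree $m$ surject onto $\OO_{X,x}/\mm_x^2$, and those vanishing at $x$ embed $X\setminus\{x\}$. If $k$ is infinite, a general form vanishing at $x$ works by Bertini's irreducibility theorem \cite{Jou}. If $k$ is finite, the conditions at $x$ hold for a fixed positive proportion of the forms. The proportion cutting $W$ in a geometrically irreducible divisor tends to one, by Charles and Poonen \cite[Theorem 1.1]{CP}.
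\end{proof}

\begin{theorem}[Bogomolov--Pirutka--Silberstein {\cite[Theorem 1.1]{BPS}}]\label{thm:bps}
On a normal proper variety over an algebraically closed field, the members of any infinite set of pairwise disjoint prime divisors are contained in fibers of one surjective morphism to a curve.
\end{theorem}

\section{Representations of a field extension}

Let $K\subset L$ have transcendence degree at least three, and let $\phi\colon L\to\Omega$ be a representation. For a finite $S\subset L$, write $\cl(S)$ for the algebraic closure of $K(S)$ in $L$, and put $\gen S=\acl(\phi(S))$.

We often choose an element of $L$ outside finitely many sets $\cl(S)$ of rank at most two. This is possible: if $x,y,z$ are independent, then so are any three of the elements $xy^iz^{i^2}$, $i\geq1$.

\subsection{Addition}

\begin{proposition}\label{prop:add}
There are a group $G$ and an additive map $\lambda\colon L\to V_F$ such that $\acl(\lambda(x))=\gen x$ for all $x\in L$.
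\end{proposition}

\begin{proof}
A \emph{chart} for an independent pair or triple $(x_i)$ in $L$ is a tuple $(a_i)$, in the space $V_F$ of some group, such that $\acl(\sum_{i\in I}a_i)=\gen{\sum_{i\in I}x_i}$ for every nonempty $I$.

Every independent triple $(x,y,z)$ has a chart. Indeed, Theorem~\ref{thm:gc} gives $(a,b,c)$ satisfying six of the seven conditions. The seventh holds because $\acl(a+c)$ and $\gen{x+z}$ both lie in $\gen{x,z}\cap\gen{y,x+y+z}$, which has transcendence degree at most one over $F$.

If two triples share a pair, Lemma~\ref{lem:qi} gives a quasi-isomorphism between their groups, and we can transport charts along it. Any two independent triples are connected by exchanging one element at a time. So we may use a single group $G$ for all charts. By Lemma~\ref{lem:qi}, the charts of a given pair form one orbit of $D_F^\times$. In particular, each of them extends to a chart of any independent triple containing the pair.

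For $x\notin K$, let $\ell(x)$ be the $D_F^\times$-orbit of first entries of charts of $(x,y)$. This orbit does not depend on $y$: given $y$ and $y'$, choose $z\notin\cl(x,y)\cup\cl(x,y')$ and compare both pairs with $(x,z)$. The charts of $(x,y)$ form the graph of a bijection $T_{xy}\colon\ell(x)\to\ell(y)$. For independent $x,y,z$ we have
\[
T_{xy}=T_{zy}\circ T_{zx}^{-1}.
\]
Consider the connected graph on $L\setminus K$ whose edges are the independent pairs. For a closed path we can use the same $z$ on all edges, so the maps $T_{xy}$ along the path compose to the identity. Hence we can choose $\lambda(x)\in\ell(x)$ so that $(\lambda(x),\lambda(y))$ is a chart for every independent pair. Set $\lambda=0$ on $K$.

If $x,y,z$ are independent, then $(\lambda(x),\lambda(y),\lambda(z))$ is a chart. So $(\lambda(x)+\lambda(y),\lambda(z))$ is a chart of $(x+y,z)$, and $\lambda$ is additive on independent pairs. For $c\in K$ and independent $z,z'$, it follows that
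\[
\lambda(c+z)-\lambda(z)=\lambda(c+z')-\lambda(z').
\]
The closure of this element lies in $\gen z\cap\gen{z'}=F$, so the element is zero. Thus $\lambda(x+z)=\lambda(x)+\lambda(z)$ whenever $z\notin\cl(x)$. Finally, for arbitrary $x,y$ take $z\notin\cl(x,y)$. Then
\[
\lambda(x+y)+\lambda(z)=\lambda(x+y+z)=\lambda(x)+\lambda(y)+\lambda(z).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:scalar}
Let $t\in L$ and $E=\gen t$. Let $\mu,\mu'\colon L\to V_E$ be additive maps such that $\mu(x)$ and $\mu'(x)$ are interalgebraic with $\phi(x)$ over $E$ for all $x$. Then $\mu'=\beta\mu$ for a unique $\beta\in D_E^\times$.
\end{lemma}

\begin{proof}
Both maps vanish exactly on $\cl(t)$. If $x,y$ are independent over $\cl(t)$, Lemma~\ref{lem:qi} gives one scalar $\beta$ with $\mu'(x)=\beta\mu(x)$ and $\mu'(y)=\beta\mu(y)$. Either equation determines $\beta$. Any two elements $x,x'\notin\cl(t)$ have a common partner $y\notin\cl(t,x)\cup\cl(t,x')$, so they give the same scalar.
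\end{proof}

\subsection{Multiplication}
For $t\neq0$, Lemma~\ref{lem:scalar} applies to $x\mapsto\lambda(x)$ and $x\mapsto\lambda(tx)$. It gives $\alpha_t\in D_{\gen t}$ with
\begin{equation}\label{eq:alpha}
\lambda(tx)=\alpha_t\lambda(x)\quad\text{in }V_{\gen t},\qquad\text{for all }x\in L.
\end{equation}
Put $\alpha_0=0$.

\begin{proposition}\label{prop:ring}
The map $\alpha\colon L\to D_\Omega$ is a ring homomorphism. Moreover $G\simeq\Ga$, and $L$ and $\Omega$ have the same characteristic.
\end{proposition}

\begin{proof}
Given $s,t$, choose $x\notin\cl(s,t)$. The equations \eqref{eq:alpha} for $s$, $t$, $s+t$ and $st$ all hold in $V_{\gen{s,t}}$. In this space
\[
\alpha_{s+t}\lambda(x)=\lambda(sx)+\lambda(tx)=(\alpha_s+\alpha_t)\lambda(x),\qquad
\alpha_{st}\lambda(x)=\alpha_s\lambda(tx)=\alpha_s\alpha_t\lambda(x),
\]
and $\lambda(x)\ne0$. Also $\alpha_1=1$. So $\alpha$ embeds $L$ into $D_\Omega$. The field $L$ does not embed into a finite-dimensional $\QQ$-algebra, so $G\simeq\Ga$. Then $D_\Omega$ has the characteristic of $\Omega$.
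\end{proof}

\begin{lemma}\label{lem:leibniz}
Suppose that $\alpha_t\in D_F$ for some $t\notin K$. Then $\alpha(L)\subseteq D_F$, and
\[
\lambda(xy)=\alpha_x\lambda(y)+\alpha_y\lambda(x)\quad\text{in }V_F,\qquad\text{for all }x,y\in L.
\]
\end{lemma}

\begin{proof}
Let $x\notin\cl(t)$ and put $w=\lambda(tx)-\alpha_t\lambda(x)\in V_F$. By \eqref{eq:alpha} for $t$ we have $\acl(w)\subseteq\gen t$. By \eqref{eq:alpha} for $x$ we have $w=\alpha_x\lambda(t)$ in $V_{\gen x}$. Lemma~\ref{lem:const} gives $\alpha_x\in D_F$ and the stated identity for the pair $(t,x)$.

The complement of $\cl(t)$ generates $L$ additively. Hence $\alpha(L)\subseteq D_F$, and the identity holds for $(t,x)$ with $x$ arbitrary. The argument now applies to every $t\notin K$, and these elements also generate $L$ additively.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rep}(1) and (2)]
Suppose that the characteristic is $p$. The conclusion of Lemma~\ref{lem:leibniz} would give $\lambda(x^p)=p\alpha_x^{p-1}\lambda(x)=0$, which is false for $x\notin K$. So $\alpha_t\notin D_F$ for all $t\notin K$. Given $t\notin K$, apply Lemma~\ref{lem:comm} to $\alpha_t$ and $\alpha_x$, where $x\notin\cl(t)$. It shows that $\alpha_t$ has order zero, with constant coefficient in $\gen t\setminus F$. By additivity, no $\alpha_t$ with $t\in L$ has a term of negative degree. Taking constant coefficients therefore gives a ring homomorphism $\sigma\colon L\to\Omega$. It satisfies $\acl(\sigma(t))=\gen t$ for all $t$.

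In characteristic zero, $\sigma=\alpha$ is itself an embedding into $\Omega$, with $\sigma(t)\in\gen t$. If $\sigma(t)\notin F$ for all $t\notin K$, then $\sigma$ is equivalent to $\phi$. Otherwise Lemma~\ref{lem:leibniz} shows that $\sigma(L)\subseteq F$ and that $\lambda\colon L\to\Omega/F$ is a $K$-derivation. So $\lambda$ is given by \eqref{eq:diff}, where $\xi_i$ is a lift of $\lambda(x_i)$.

For uniqueness, let $\sigma,\sigma'$ be embeddings equivalent to $\phi$. By Lemma~\ref{lem:scalar} with $t=1$, there is $\beta\in D_F^\times$ with $\sigma'=\beta\sigma$ as maps to $\Omega/F$. Now let $t\in L$ be arbitrary and $x\notin\cl(t)$. Computing $\sigma'(tx)$ in $V_{\gen t}$ in two ways gives $\sigma'(t)\beta=\beta\sigma(t)$. In characteristic zero this says $\sigma'=\sigma$. In characteristic $p$, the lowest coefficients give $\sigma'(t)=\sigma(t)^{p^r}$, where $r$ is the order of $\beta$.
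\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ftpg}]
We may assume that all four fields are perfect. The isomorphism gives a representation $\phi$ of $L$, with $F=\ol{K'}$ and $\Omega=\ol{L'}$.

Suppose that $\phi$ is equivalent to \eqref{eq:diff}, and let $x,y\in L'$ be independent. Then $x,y,xy$ are interalgebraic with three linearly dependent linear forms in the $\xi_i$. After scaling, the third form is the sum of the first two. Lemma~\ref{lem:qi} then gives a quasi-isomorphism between $\Ga$ and $\Gm$, which does not exist. So $\phi$ is equivalent to an embedding $\sigma\colon L\to\Omega$.

For $\gamma\in\Aut(\Omega/L')$, the embedding $\gamma\sigma$ is equivalent to $\sigma$. Hence $\gamma\sigma(x)=\sigma(x)^{p^r}$ for a fixed $r$, where $p^r$ is read as $1$ in characteristic zero. For $x\notin K$, the element $\sigma(x)$ is transcendental over the prime field and has a finite orbit under $\gamma$. This forces $\gamma\sigma=\sigma$. Thus $\sigma(L)\subseteq L'$.

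In the same way the inverse isomorphism gives an embedding $L'\to L$. By uniqueness in Theorem~\ref{thm:rep}, both composites are powers of the Frobenius. So $\sigma$ is onto $L'$. It takes $K$ onto $K'$ because it preserves ranks, and its uniqueness is again part of Theorem~\ref{thm:rep}.
\end{proof}

\subsection{Finite submatroids}

\begin{proof}[Proof of Theorem~\ref{thm:rep}(3)]
Suppose that every finite $T\supseteq S$ has a representation $\phi_T$, in some $F_T\subset\Omega_T$, for which there is no such homomorphism. Choose an ultrafilter on the set of these $T$ which contains $\{T: x\in T\}$ for each $x\in L$.

Let $F$, $\Omega$ and $\gen{S'}$, for finite $S'\subset L$, now denote the ultraproducts of the corresponding fields. By a group we now mean a family $(G_T)$. The spaces $V_E$, the skew fields $D_E$, closures, independence, orders and constant coefficients are all taken factor by factor. The statements of Section~\ref{sec:groups} each concern finitely many elements, groups and closed fields, so they remain true in this reading by \L o\'s's theorem. So does the rank equality for each finite subset of $L$.

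The construction of $\sigma$ in part (1) uses nothing else about $\Omega$. (Here $G\simeq\Ga$ because $p=0$ in $D_\Omega$.) It gives a ring homomorphism $\sigma\colon L\to\Omega$ such that, for each $s\in S$, almost every component of $\sigma(s)$ is interalgebraic with $\phi_T(s)$. The ring $\FF_p[S]$ is finitely presented, so these components satisfy all its relations for almost every $T$. This contradicts the choice of $\phi_T$.
\end{proof}

\begin{corollary}\label{cor:univ}
Let $W\subseteq\mathbb A^n$ be a closed subvariety over $\ol\FF_p$. There is a finite algebraic matroid of rank $\max(3,\dim W)$, with marked elements $e_1,\dots,e_n$, that has the following property. In every algebraic representation, the marked elements are interalgebraic with the respective coordinates of a generic point of $W_F$, for some embedding $\ol\FF_p\to F$.
\end{corollary}

\begin{proof}
Take $K=\ol\FF_p$, and let $L$ be $K(W)$ with variables adjoined if $\dim W<3$. Let $S$ consist of the coordinates $e_i$ and the coefficients of a finite system of equations for $W$. Take $T$ from Theorem~\ref{thm:rep}(3), enlarged to contain a transcendence basis. The homomorphism embeds the finite field generated by the coefficients into $F$, and we extend this embedding to $K$. The image of $(e_i)$ is then a point of $W_F$ of transcendence degree $\dim W$.
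\end{proof}

\section{Pencils and homeomorphisms}

Let $X$ and $Y$ be as in Theorem~\ref{thm:top}, and let $\Phi\colon|X|\to|Y|$ be a homeomorphism. It preserves dimensions of closed sets. Put $n=\dim X=\dim Y$. We replace $k$ and $k'$ by $H^0(X,\OO_X)$ and $H^0(Y,\OO_Y)$. By normality these fields are algebraically closed in the function fields, so $X$ and $Y$ are geometrically irreducible. Degrees refer to a fixed projective embedding of $Y$.

\subsection{Corresponding functions}
For $f\in k(X)\setminus k$, the \emph{pencil} $\Pen(f)$ is the set of prime divisors on which $f$ has a pole or restricts to an element algebraic over $k$. It is infinite, and it depends only on the interalgebraicity class of $f$.

The algebraic closure of $k(f)$ in $k(X)$ defines a rational map to a curve with geometrically irreducible generic fiber. On a small enough dense open $U\subseteq X$, the members of $\Pen(f)$ which meet $U$ therefore cut out exactly the nonempty closed fibers of a morphism to a curve. We call such a set $U$, on which $f$ is also regular, \emph{adapted} to $f$. Smaller open sets are again adapted. The members of $\Pen(f)$ are pairwise disjoint in $U$, and
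\begin{equation}\label{eq:horizontal}
\parbox{0.85\linewidth}{a prime divisor that meets $U$, and is disjoint in $U$ from infinitely many members of $\Pen(f)$, belongs to $\Pen(f)$.}
\end{equation}
None of this requires normality.

\begin{definition}
A function $g\in k'(Y)\setminus k'$ is a \emph{counterpart} of $f$ if $\Phi(D)\in\Pen(g)$ for infinitely many $D\in\Pen(f)$.
\end{definition}

\begin{lemma}\label{lem:rank}
Let $g_i$ be a counterpart of $f_i$ for $i=1,\dots,m$. Then $\Phi(\Pen(f_i))$ and $\Pen(g_i)$ differ by finitely many divisors. For all points $x$ of a dense open subset of $X$,
\[
\trdeg_k\{f_1(x),\dots,f_m(x)\}=\trdeg_{k'}\{g_1(\Phi(x)),\dots,g_m(\Phi(x))\}.
\]
\end{lemma}

\begin{proof}
Choose $U$ adapted to all $f_i$ such that $\Phi(U)$ is adapted to all $g_i$. By \eqref{eq:horizontal}, applied on both sides, $\Phi$ matches the members of $\Pen(f_i)$ meeting $U$ with the members of $\Pen(g_i)$ meeting $\Phi(U)$.

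Let $W$ be the closure of $x$ in $U$. For a closed point $z\in W$, let $D_i(z)$ be the member of $\Pen(f_i)$ through $z$. Near $z$, the set $W\cap\bigcap_iD_i(z)$ is a fiber of $(f_1,\dots,f_m)\colon W\to\mathbb A^m$. For general $z$, its local codimension in $W$ is the transcendence degree on the left. This description is preserved by $\Phi$.
\end{proof}

\begin{lemma}\label{lem:bounded}
Suppose that for some $N$ there are infinitely many $D\in\Pen(f)$ such that $\Phi(D)$ has a geometric component of degree at most $N$. Then $f$ has a counterpart.
\end{lemma}

\begin{proof}
Let $U$ be adapted to $f$, and let $\ol V$ be the reduced base change of $\Phi(U)$ to $\ol{k'}$. For each of the given $D$ that meets $U$, choose one such component. The chosen divisors are pairwise disjoint in $\ol V$. Let $T$ be a component, of dimension $d>0$, of their closure in the Chow variety. After shrinking $T$, its closed points parametrize distinct prime divisors $I_t\subset\ol V$, and the incidence set $I\subset\ol V\times T$ is irreducible. The projection $I\to\ol V$ is dominant, with general fibers of dimension $d-1$.

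Consider
\[
J=\{(y,t,t'): t\ne t',\ y\in I_t\cap I_{t'}\}.
\]
Its image in $T\times T$ is constructible and misses a dense set. Its fibers over $T\times T$ have dimension at most $n-2$. Hence $\dim J<n+2(d-1)$. It follows that a general fiber of $I\to\ol V$ is a single point. So the function field of $I$ is purely inseparable over that of $\ol V$. A suitable power of a nonconstant function on $T$ is then a rational function $h$ on $\ol V$, and $\Pen(h)$ contains infinitely many of the chosen divisors.

By \eqref{eq:horizontal}, the pencil $\Pen(h)$ contains all geometric components of $\Phi(D)$ for all but finitely many $D\in\Pen(f)$. This set of components is stable under $\Aut(\ol{k'}/k')$. So each conjugate of $h$ over $k'(Y)$ has a pencil sharing infinitely many members with $\Pen(h)$. By the proof of Lemma~\ref{lem:rank}, applied to the identity map, these conjugates are interalgebraic with $h$. Any nonconstant coefficient of the minimal polynomial of $h$ over $k'(Y)$ is therefore a counterpart of $f$.
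\end{proof}

\subsection{Branches along the base locus}
Let $\LL$ be a line bundle on $X$, and let $s_0$ and $s$ be sections of $\LL$ and $\LL^m$, with $m\geq1$. We call $f=s/s_0^m$ \emph{transverse} if $B=Z(s_0,s)$ is geometrically irreducible and contains a closed point $x$ such that
\begin{equation}\label{eq:transverse}
\parbox{0.85\linewidth}{$X$ is regular at $x$, $Y$ is regular at $\Phi(x)$, and $s_0,s$ are part of a regular system of parameters at $x$.}
\end{equation}
In that case $B$ has codimension two, and \eqref{eq:transverse} holds on a dense open subset of $B$.

\begin{proposition}\label{prop:branch}
Let $f$ be transverse. There are infinitely many $D\in\Pen(f)$, any two of which meet exactly in $B$, such that the normalization of $\Phi(D)$ has exactly one point over the generic point of $\Phi(B)$.
\end{proposition}

\begin{proof}
Let $P$ be a monic irreducible polynomial over $k$, of degree $e$. If $k$ is infinite we require $e=1$. In either case there are infinitely many choices. Let $k_1=k(\theta)$, where $\theta$ is a root of $P$.

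Choose a closed point $x\in B$ satisfying \eqref{eq:transverse} for which $\kappa(x)\otimes_kk_1$ is a field. Such points are dense in $B$. For finite $k$ this follows from the Lang--Weil estimate, which gives points of every large prime degree on any dense open subset of $B$. Since $n\ge3$, we can choose $w$ so that $s_0,s,w$ are part of a regular system of parameters at $x$. Let $b\in B$ be the point given by the prime $(s_0,s,w)$, and put $R=\OO_{X,b}$. The points $b$ obtained in this way are dense in $B$.

The ring $\OO_{X,x}\otimes_kk_1$ is regular local, with the same parameters as $\OO_{X,x}$. Hence $R\otimes_kk_1$ is regular local with parameters $s_0,s,w$, and
\[
R_1=(R\otimes_kk_1)/(s-\theta s_0^m)
\]
is regular local with parameters $s_0,w$. The image of the finite map $\Spec R_1\to\Spec R$ is the zero set of the section $s_0^{me}P(f)$. So exactly one component $D$ of the zero set of this section on $X$ contains $B$, and $D\cap\Spec R$ is that image. The divisor $D$ belongs to $\Pen(f)$. The divisors obtained from different polynomials $P$ meet exactly in $B$.

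\begin{claim}\label{claim:cut}
Every irreducible closed subset of dimension one in $D\cap\Spec R$ is the intersection of $D$ with a closed subset of $\Spec R$ of pure codimension one.
\end{claim}

\begin{proof}
The subset is the image of $Z(u)$ for a prime element $u$ of the factorial ring $R_1$. It suffices to show that a power of $u$, multiplied by a unit, comes from $R$. This is clear if $e=1$ or if $u$ is associated to $s_0$. Otherwise $k$ has characteristic $p>0$. Since $R_1/(s_0)$ is a discrete valuation ring with parameter $w$, we may assume $u=w^r+s_0v$ with $v\in R_1$. The ideal $s_0^{me}R_1$ lies in the image of $R$, because $\theta^is_0^{me}=s^is_0^{m(e-i)}$ for $0\le i<e$. Thus $u^q=w^{rq}+s_0^qv^q$ comes from $R$ when $q\ge me$ is a power of $p$.
\end{proof}

The space $\Spec R$ is the set of generizations of $b$, so the claim is a topological statement. It therefore holds for $\Phi(D)$ at $\Phi(b)$. Let $A$ be the local ring of $\Phi(D)$ at $\Phi(b)$, a domain of dimension two. The ring $\OO_{Y,\Phi(b)}$ is regular, hence factorial. So every height one prime of $A$ is the radical of a principal ideal.

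\begin{claim}\label{claim:local}
The normalization $\tilde A$ of $A$ is local.
\end{claim}

\begin{proof}
Suppose that $\mm_1\ne\mm_2$ are maximal ideals of $\tilde A$. Both have height two. Take a nonzero $c\in A$ with $A[1/c]=\tilde A[1/c]$. By prime avoidance there is $u\in\mm_1\setminus\mm_2$ lying in no height one prime that contains $c$. Let $\mathfrak p$ be a height one prime of $\tilde A$ containing $u$. Then $\mathfrak p\not\subseteq\mm_2$. Since $c\notin\mathfrak p$, it is the only prime over $\mathfrak p\cap A$.

Write $\mathfrak p\cap A=\sqrt{aA}$. The element $a$ lies in the maximal ideal of $A$, hence in $\mm_2$. So it lies in a height one prime $\mathfrak q\subset\mm_2$. The prime $\mathfrak q\cap A$ contains $a$ and is not maximal, so it equals $\mathfrak p\cap A$. Thus $\mathfrak q=\mathfrak p$, a contradiction.
\end{proof}

Suppose that the normalization of $\Phi(D)$ had two points over the generic point of $\Phi(B)$. Then it would have at least two points over every point of a dense open subset of $\Phi(B)$. This subset contains one of the points $\Phi(b)$, contrary to Claim~\ref{claim:local}.
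\end{proof}

\begin{proposition}\label{prop:transverse}
Every transverse function has a counterpart.
\end{proposition}

\begin{proof}
Let $D_1,D_2,\dots$ be divisors given by Proposition~\ref{prop:branch}. We verify the hypothesis of Lemma~\ref{lem:bounded}.

Cut $Y$ by $n-2$ hyperplanes with indeterminate coefficients. This gives a projective surface $\Sigma$ over the field $E$ generated over $k'$ by these coefficients. The morphism $\Sigma\to Y$ is a localization of a vector bundle, namely the incidence variety. So pullback to $\Sigma$ preserves normality, and it preserves integrality whenever the result is nonempty. Closed sets of dimension less than $n-2$ have empty pullback. Consequently $\Phi(B)$ gives a single closed point $o\in\Sigma$, and the $\Phi(D_i)$ give integral curves $C_i$ that meet each other only in $o$. The normalization $\tilde C_i$ has a single point $o_i$ over $o$. By Bertini's theorem, $\Sigma$ is geometrically irreducible, and the geometric components of $C_i$ have the same degrees as those of $\Phi(D_i)$.

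Pass to a resolution of $\Sigma$ \cite{Lip}. Its group of divisors modulo numerical equivalence has finite rank. Hence there are nonzero effective divisors $P\equiv Q$, without common components, supported on strict transforms of the $C_i$. Pass to a higher regular model on which the sum of the ideals of $P$ and $Q$ defines a Cartier divisor $M$. Subtracting $M$ from the pullbacks of $P$ and $Q$ gives disjoint nonzero effective divisors $P^*\equiv Q^*$. In particular $(P^*)^2=0$. Let $C_i^*$ be the strict transform of $C_i$ on this model.

Suppose that $C_i$ does not occur in $P$ or $Q$. The pullbacks of $P$ and $Q$ to $\tilde C_i$ are multiples of $o_i$ of the same degree, so they are equal. The pullback of $M$ is their minimum, so it equals both. Therefore
\[
P^*\cdot C_i^*=0.
\]
By the Hodge index theorem, the intersection form on $(P^*)^\perp/\mathbb RP^*$ is negative definite. A negative definite space of dimension $r$ contains at most $2r$ nonzero vectors with pairwise nonnegative products. So all but finitely many $C_i^*$ are numerically proportional to $P^*$, and these curves are pairwise disjoint.

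Now extend scalars to $\ol E$, reduce and normalize. Choose an irreducible curve over each of the disjoint curves $C_i^*$. By Theorem~\ref{thm:bps}, the chosen curves lie in fibers of a morphism to a curve. The pullback of the hyperplane class is nef, so its degree on them is at most its degree on a fiber. Thus infinitely many $C_i$, and hence infinitely many $\Phi(D_i)$, have a geometric component of bounded degree.
\end{proof}

\subsection{Arbitrary pencils}
We reach the remaining points of the geometry by intersecting lines.

\begin{lemma}\label{lem:meet}
Let $f,f_1,f_3\in k(X)$ be algebraically independent. Let $(f_2,f_4)$ be either $(f+f_1,f+f_3)$ or $(ff_1,ff_3)$. If $f_1,\dots,f_4$ have counterparts, then so does $f$.
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_4$ be the counterparts, and put $\pi=(g_1,g_2)$ and $\pi'=(g_3,g_4)$. By Lemma~\ref{lem:rank} these maps to $\mathbb A^2$ are dominant. Restrict them to a dense open subset of $Y$ on which they are morphisms whose fibers have pure dimension $n-2$.

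On all but finitely many $D\in\Pen(f)$, the functions $f_1,f_3$ remain independent, whereas each of the pairs $(f_1,f_2)$ and $(f_3,f_4)$ has transcendence degree one. By Lemma~\ref{lem:rank}, after discarding finitely many more $D$, the same holds for the $g_i$ on each geometric component $W$ of $\Phi(D)$.

Thus $\pi(W)$ and $\pi'(W)$ are dense in curves. Let $\Gamma$ be a component of a general fiber of $\pi|_W$. It has dimension $n-2$, so it is a component of a fiber of $\pi$. The function $g_3$ is not constant on $\Gamma$, so $\pi'(\Gamma)$ and $\pi'(W)$ have the same closure $C$. Finally, $W$ is the closure of a component of $\pi'^{-1}(C)$. B\'ezout's theorem bounds the degrees of $\Gamma$, $C$ and $W$ in turn, in terms of $Y$, $\pi$ and $\pi'$ only. Now apply Lemma~\ref{lem:bounded}.
\end{proof}

\begin{theorem}\label{thm:pencils}
Every $f\in k(X)\setminus k$ has a counterpart. Taking counterparts is an isomorphism between the geometries of $k\subset k(X)$ and $k'\subset k'(Y)$.
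\end{theorem}

\begin{proof}
Choose a closed point $x$ such that $X$ is regular at $x$ and $Y$ is regular at $\Phi(x)$. Lemma~\ref{lem:bertini} gives a section $s_0$ of a very ample line bundle $\LL$ such that $Z(s_0)$ is geometrically irreducible and $s_0\in\mm_x\setminus\mm_x^2$. Put $A_m=s_0^{-m}H^0(X,\LL^m)$. The increasing union $A=\bigcup_mA_m$ is a ring with fraction field $k(X)$.

Apply Lemma~\ref{lem:bertini} again, to $Z(s_0)$ and the span of $s_0$ in $\mm_x/\mm_x^2$. For all large $m$ it gives a transverse function $u=s/s_0^m$. Every element of $u+A_{m-1}$ is transverse too, because the ideal $(s_0,s)$ is unchanged. By Proposition~\ref{prop:transverse}, all these functions have counterparts.

Fix algebraically independent $h_1,h_2,h_3\in A$. Given $f\in A\setminus k$, take $m$ so large that $f$ and the $h_i$ lie in $A_{m-1}$. The set $\{u,u+h_1,u+h_2,u+h_3\}$ has rank at least three, so it contains $f_1,f_3$ such that $f,f_1,f_3$ are independent. The additive case of Lemma~\ref{lem:meet} shows that $f$ has a counterpart.

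Now let $f=a/b\notin k$ with $a,b\in A$. Choose $f_1,f_3$ in $\{b,bh_1,bh_2,bh_3\}$ such that $f,f_1,f_3$ are independent. Then $f_1,f_3,ff_1,ff_3\in A\setminus k$, and the multiplicative case of Lemma~\ref{lem:meet} applies.

By Lemma~\ref{lem:rank} at the generic point, taking counterparts is well defined on the geometry and preserves ranks. The same construction for $\Phi^{-1}$ gives its inverse.
\end{proof}

\section{Reconstruction}

Theorems~\ref{thm:ftpg} and~\ref{thm:pencils} recover the function field up to perfect closure. We now recover the local rings from the base points of pencils.

\begin{lemma}\label{lem:base}
A closed point $x\in X$ lies on infinitely many members of $\Pen(f)$ if and only if neither $f$ nor $1/f$ belongs to $\OO_{X,x}$.
\end{lemma}

\begin{proof}
If $f$ or $1/f$ is regular at $x$, the members through $x$ are components of a single fiber. Otherwise, by normality, $f$ has a zero $D_0$ and a pole $D_\infty$ through $x$. Let $P$ be a monic irreducible polynomial over $k$ with $P(0)\ne0$. The function $1/P(f)$ vanishes on $D_\infty$ and is a nonzero constant on $D_0$, so it is not regular at $x$. Hence $P(f)$ vanishes on a prime divisor through $x$. Different polynomials $P$ give different members of $\Pen(f)$.
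\end{proof}

\begin{theorem}[Theorem~\ref{thm:top}]
The homeomorphism $\Phi$ is induced by an isomorphism $X^\perf\to Y^\perf$, which is unique up to a power of the Frobenius.
\end{theorem}

\begin{proof}
By Theorems~\ref{thm:pencils} and~\ref{thm:ftpg}, there is an isomorphism $\sigma\colon k(X)^\perf\to k'(Y)^\perf$ which matches the fields of constants and takes each nonconstant function to a counterpart. Here the pencil of an element of the perfect closure is the pencil of a suitable $p$-power of it.

Fix a closed point $x\in X$, and consider the local rings
\[
R=\OO_{X,x}^\perf,\qquad R'=\sigma^{-1}\bigl(\OO_{Y,\Phi(x)}^\perf\bigr),
\]
with maximal ideals $\mm$ and $\mm'$. By Lemmas~\ref{lem:rank} and~\ref{lem:base}, every nonzero $f\in k(X)^\perf$ satisfies
\begin{equation}\label{eq:union}
f\in R\ \text{ or }\ 1/f\in R\qquad\Longleftrightarrow\qquad f\in R'\ \text{ or }\ 1/f\in R'.
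\end{equation}

Suppose that $f\in R\setminus R'$. Then $1/f\in\mm'$. Since $\dim R'\geq2$, we can choose a nonzero $u\in\mm'$ lying in none of the finitely many height one primes of $R'$ that contain $1/f$. We may assume that $u\in R$. Indeed, otherwise $1/u\in\mm$ by \eqref{eq:union}, so $u/(1+u)\in R$, and this element differs from $u$ by a unit of $R'$. Now $uf\in R$. But $uf$ has both a zero and a pole among the height one primes of $R'$, which contradicts \eqref{eq:union}. Thus $R\subseteq R'$, and by symmetry $R=R'$.

The ring of sections of $\OO_{X^\perf}$ on a nonempty open set is the intersection of the local rings at its closed points, and likewise for $Y$. So $\Phi$ and $\sigma$ together form an isomorphism of schemes $X^\perf\to Y^\perf$. Any other isomorphism inducing $\Phi$ also takes functions to counterparts, so uniqueness follows from Theorem~\ref{thm:ftpg}.
\end{proof}

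\end{document}
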